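\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\Nuc}{\mathcal N}
\newcommand{\Ct}{\widetilde{\mathcal C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\spn}{\operatorname{span}}

\title[Nuclear perturbations of multiplication operators]
{Invariant subspace problem for nuclear perturbations of
multiplication operators on $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $N$ be a multiplication operator on a complex $L^p$ space and let $K$
be nuclear. We prove that for $1<p<\infty$ the operator $N+K$ is scalar or
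has a nontrivial hyperinvariant subspace. For $p=1$ this is false: there
is a nuclear perturbation of a diagonal operator on $\ell^1$ with no
nontrivial invariant subspace. No such perturbation is $r$-nuclear for
any $r<1$. We also construct a compact perturbation of a real diagonal
operator on $\ell^1$ with no nontrivial invariant subspace.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a complex Banach space. An operator $T\in\mathcal B(X)$ is
\emph{transitive} if $\{0\}$ and $X$ are its only closed invariant
subspaces. A closed subspace is \emph{hyperinvariant} for $T$ if it is
invariant under all operators commuting with $T$.
Halmos~\cite{Halmos} and Pearcy~\cite{Pearcy} asked whether a rank-one
perturbation of a normal operator, in particular of a diagonal operator
on $\ell^2$, can be transitive. On $L^p$, normal operators correspond to
multiplications by bounded functions and trace-class operators to nuclear
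operators. The question then takes the following form.

\begin{problem}\label{prob}
Let $1\le p<\infty$, let $N$ be a multiplication operator on an
infinite-dimensional $L^p$ space, for example a diagonal operator on
$\ell^p$, and let $K$ be nuclear. Must $N+K$ have a nontrivial invariant
subspace?
\end{problem}

Measure spaces are always $\sigma$-finite. For $0<r\le1$, we call $K$
\emph{$r$-nuclear} if $Kx=\sum_js_j\langle x,\beta_j\rangle\alpha_j$ with
$\|\alpha_j\|,\|\beta_j\|\le1$, $s_j\ge0$ and $\sum s_j^r<\infty$.
\emph{Nuclear} means $1$-nuclear, and the nuclear norm $\|K\|_\Nuc$ is
the infimum of $\sum s_j$.

For $p=2$, partial answers were given in \cite{FJKP,FX,GG1,GG2}, and
Guo, Jiang, Wang and Zhu~\cite{GJWZ} recently gave a complete affirmative
answer. Outside Hilbert space, Klaja~\cite{Klaja} and Albrecht and
Chevreau~\cite{AC} found invariant subspaces under additional conditions
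on $N$ and $K$. As far as we know, for $p\ne2$ the problem was open even
for perturbations of rank one. Transitive operators exist on $\ell^1$ by
work of Read~\cite{Read1,Read2}, and on $\ell^2$ by the recent
construction in~\cite{Claude}; see also \cite{Tao,Badea}. Those examples
are built from shifts and nilpotent blocks.

Our first two results solve Problem~\ref{prob} for every $p$.

\begin{theorem}\label{main:Lp}
Let $1<p<\infty$, let $N$ be a multiplication operator on $L^p$, and let
$K$ be nuclear. If $N+K$ is not scalar, then it has a nontrivial
hyperinvariant subspace.
\end{theorem}

\begin{theorem}\label{main:l1}
For every $\varepsilon>0$ there are a bounded diagonal operator $D$ on
$\ell^1$ and a nuclear operator $K$ with $\|K\|_\Nuc<\varepsilon$ such
that $D+K$ is transitive.
\end{theorem}

The next result shows that the exponent $r=1$ in Theorem~\ref{main:l1}
cannot be lowered. It also answers Pearcy's question on every space with
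an unconditional basis.

\begin{theorem}\label{main:small}
In each of the following cases, $N+K$ is scalar or has a nontrivial
hyperinvariant subspace.
\begin{enumerate}
\item $N$ is a multiplication operator on $L^1$, and $K$ is $r$-nuclear
for some $r<1$.
\item $N$ is diagonal with respect to an unconditional basis of a Banach
space, and $K$ has finite rank.
\end{enumerate}
\end{theorem}

Our last result concerns another old question: does every compact
perturbation of a Hermitian operator have a nontrivial invariant
subspace? Simoni\v c~\cite{Simonic} proved that it does on real Hilbert
space. The complex Hilbert space case is not settled here. On $\ell^1$,
where real diagonal operators are Hermitian, the answer is negative.

\begin{theorem}\label{main:herm}
For every $\varepsilon>0$ there are a diagonal operator $D$ on $\ell^1$
with entries in $[0,1]$ and a compact operator $K$ with
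$\|K\|<\varepsilon$ such that $D+K$ is transitive.
\end{theorem}

Section~\ref{sec:cauchy} proves a weak-type estimate for Cauchy
transforms of measures whose values are nuclear operators on $\ell^q$.
In Section~\ref{sec:local}, this estimate lets us carry the construction
of locally polynomially bounded vectors in~\cite{GJWZ} over to function
spaces. Section~\ref{sec:move} shows that on $\ell^1$ a small nuclear
perturbation can move an eigenvalue over a long distance.
The four theorems are proved in Section~\ref{sec:proofs}.

\section{Cauchy transforms of nuclear-valued measures}\label{sec:cauchy}

We write $m_2$ for area, $B(z,r)$ for an open disk, and $\gamma$ for
analytic capacity. The capacity of a Borel set is the supremum of the
capacities of its compact subsets. For a complex measure $\xi$, let
\[
 \mathcal C_t\xi(z)=\int_{|z-w|>t}\frac{d\xi(w)}{z-w},\qquad
 \mathcal C_*\xi=\sup_{t>0}|\mathcal C_t\xi|.
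\]
A compactly supported positive measure $\nu$ is \emph{admissible} if
$\nu(B(z,r))\le r$ for all disks and each map $g\mapsto\mathcal C_t(g\nu)$
is a contraction on $L^2(\nu)$. Such a measure has no atoms, and its
restrictions are admissible.

We need the following known facts. Parts (1)--(3) are due to Tolsa and to
Nazarov, Treil and Volberg; see \cite{TolsaActa,NTV} and
\cite[Chapters~2, 4, 6 and~8]{TolsaBook}. Part~(4) is
\cite[Lemma~B]{ARS} in the dual form given in \cite[Lemma~2.7]{GJWZ}.

\begin{lemma}\label{cau:known}
There are absolute constants $c_0,C_0>0$ such that the following hold.
\begin{enumerate}
\item Every compact set $L$ carries an admissible measure $\nu$ with
$\nu(L)\ge c_0\gamma(L)$.
\item If $\nu$ is admissible and $1<s<\infty$, then
$\|\mathcal C_*(g\nu)\|_{L^s(\nu)}\le C_s\|g\|_{L^s(\nu)}$, where $C_s$
depends only on $s$.
\item If $\nu$ is admissible and $\xi$ is a finite complex measure, then
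$\lim_{t\to0}\mathcal C_t\xi$ exists $\nu$-almost everywhere.
\item If $Y\subset B(z_0,r)$ is Borel and $\gamma(Y)<c_0r$, then there is
a bounded Borel function $h$, vanishing off $B(z_0,r)\setminus Y$, with
\[
 \int|h|\,dm_2\le C_0,\qquad
 \int\varphi h\,dm_2=\varphi(z_0)\quad(\varphi\in\CC[z]).
\]
\end{enumerate}
\end{lemma}

For $r>0$, let $k_r(u)=\bar u/\max\{r,|u|\}^2$, and for a vector measure
$\mu$ let $\Ct_r\mu(z)=\int k_r(z-w)\,d\mu(w)$. This kernel is an average
of truncated Cauchy kernels:
\begin{equation}\label{cau:average}
 k_r(u)=\frac2{r^2}\int_0^r\frac{\mathbf1_{\{|u|>t\}}}{u}\,t\,dt.
\end{equation}
It satisfies $|k_r(u)|\le1/\max\{r,|u|\}$ and
$|1-uk_r(u)|\le\mathbf1_{\{|u|<r\}}$. Also
\begin{equation}\label{cau:smooth}
 |k_r(u)-k_r(u')|\le\frac{4|u-u'|}{|u|^2}
 \qquad\text{if }|u-u'|\le|u|/2.
\end{equation}

Fix $1<q<\infty$, with conjugate exponent $q'$. All pairings are bilinear.
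In this section $C$ denotes constants depending only on $q$.
Estimates such as the next one are known from vector-valued
Calder\'on--Zygmund theory~\cite{GM}. We prove the form we need by the
method of~\cite{NTV}.

\begin{lemma}\label{cau:vector}
Let $\nu$ be admissible and let $\eta=\sum_{i=1}^nv_i\delta_{w_i}$, where
$v_i\in\ell^q$. Then
\[
 \nu\{\|\Ct_r\eta\|>t\}\le\frac Ct\sum_i\|v_i\|\qquad(r,t>0).
\]
\end{lemma}

\begin{proof}
Assume that all $v_i\ne0$, and set $M=\sum\|v_i\|$ and $u_i=v_i/\|v_i\|$.
By homogeneity it suffices to prove that
$\nu\{\|\Ct_r\eta\|>C_{q'}+4\}\le8M$. We may assume $\nu(\CC)>M$.
Since $\nu$ has no atoms, we can successively choose $\rho_i>0$ and
disjoint Borel sets $E_i$ such that
\[
 B(w_i,\rho_i)\setminus\bigcup_{j<i}E_j\subset E_i\subset
 \overline{B(w_i,\rho_i)},\qquad \nu(E_i)=\|v_i\|.
\]
Their union $E$ has measure $M$ and contains every $B(w_i,\rho_i)$. Set
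\[
 S(z)=\sum_i\mathbf1_{\{|z-w_i|>2\rho_i\}}\,u_i
      \int_{E_i}k_r(z-w)\,d\nu(w).
\]
For $z\notin E$, \eqref{cau:smooth} gives
\[
 \|\Ct_r\eta(z)-S(z)\|\le\sum_i\|v_i\|
 \left(\frac{\mathbf1_{\{|z-w_i|\le2\rho_i\}}}{\rho_i}
 +\frac{4\rho_i\mathbf1_{\{|z-w_i|>2\rho_i\}}}{|z-w_i|^2}\right).
\]
By the growth condition, the right side has $\nu$-integral at most $6M$.
Hence $\|\Ct_r\eta-S\|\le1$ outside a set of measure at most $7M$.

Suppose that $\|S\|>C_{q'}+3$ on a set $F$ with $\nu(F)=M$. Choose a
Borel map $g=(g_j)$ into the unit ball of $\ell^{q'}$, vanishing off $F$,
with $\langle S,g\rangle=\|S\|$ on $F$. Then
\[
 (C_{q'}+3)M<\sum_i\int_{E_i}\Bigl\langle u_i,
 \int_{|z-w_i|>2\rho_i}k_r(z-w)g(z)\,d\nu(z)\Bigr\rangle d\nu(w).
\]
For $w\in E_i$, the inner domain consists of $\{|z-w|>3\rho_i\}$ and a
subset of $\{\rho_i<|z-w|\le3\rho_i\}$. The second part contributes a
vector of norm at most $3$. By \eqref{cau:average}, the $j$th coordinate
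of the first part is bounded by $\mathcal C_*(g_j\nu)(w)$.
By H\"older's inequality and Lemma~\ref{cau:known}(2), the right side is
therefore at most
\[
 3M+M^{1/q}\Bigl(\sum_j\|\mathcal C_*(g_j\nu)\|_{L^{q'}(\nu)}^{q'}
 \Bigr)^{1/q'}\le(3+C_{q'})M.
\]
This contradiction shows that $\nu\{\|S\|>C_{q'}+3\}\le M$.
\end{proof}

Let $\Nuc$ be the separable Banach space of nuclear operators on
$\ell^q$, and write $(b\otimes a)e=\langle e,a\rangle b$.
An \emph{$\Nuc$-measure} is a measure $\mu=M_0\tau$, where $\tau$ is
finite, positive and compactly supported, and $M_0\in L^1(\tau;\Nuc)$.
We write $|\mu|=\|M_0\|_\Nuc\,\tau$ and $\|\mu\|=|\mu|(\CC)$.
The next proof uses stable random variables in the way Gaussian variables
are used in \cite[Lemma~2.4]{GJWZ}.

\begin{lemma}\label{cau:operator}
Let $\nu$ be admissible and let $\mu$ be an $\Nuc$-measure. Then, for the
operator norm,
\begin{equation}\label{cau:weak}
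 \nu\{\|\Ct_r\mu\|>t\}\le C\|\mu\|/t\qquad(r,t>0).
\end{equation}
Moreover, there are $r_n\to0$ and a Borel map $\Theta$ from $\CC$ to the
compact operators on $\ell^q$ such that
$\|\Ct_{r_n}\mu-\Theta\|\to0$ $\nu$-almost everywhere.
\end{lemma}

\begin{proof}
Transposition interchanges $q$ and $q'$, so in proving \eqref{cau:weak}
we may assume $q'\le2$. Since $k_r$ is bounded and uniformly continuous,
approximation and Fatou's lemma reduce the proof to finite sums
$\mu=\sum_i(b_i\otimes a_i)\delta_{w_i}$ with finitely supported vectors
$a_i$, and with $M=\sum\|a_i\|\|b_i\|$ in place of $\|\mu\|$.

Let $\theta=(\theta_j)$ be a sequence of independent standard
rotation-invariant complex $q'$-stable variables. For finitely supported
$a$, the variable $\langle\theta,a\rangle$ has the law of
$\|a\|_{q'}\theta_1$. Since $q'>1$, we have $\mathbb E|\theta_1|<\infty$.
If $\|\Ct_r\mu(z)\|>t$, choose a unit vector $u\in\ell^{q'}$ with
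$\|\Ct_r\mu(z)^*u\|>t$. Then
\[
 \mathbb P\{\|\Ct_r\mu(z)\theta\|>t\}
 \ge\mathbb P\{|\langle\theta,\Ct_r\mu(z)^*u\rangle|>t\}
 \ge\mathbb P\{|\theta_1|\ge1\}=:\kappa>0.
\]
Apply Lemma~\ref{cau:vector} to
$\sum_i\langle\theta,a_i\rangle b_i\delta_{w_i}$ and take expectations.
This gives $\kappa\,\nu\{\|\Ct_r\mu\|>t\}\le C\,\mathbb E|\theta_1|\,M/t$,
which proves \eqref{cau:weak}.

Let $\mu_k$ be the compression of $\mu$ to the first $k$ coordinates.
Dominated convergence gives $\|\mu-\mu_k\|\to0$. By
Lemma~\ref{cau:known}(3) and \eqref{cau:average}, $\Ct_r\mu_k$ converges
$\nu$-almost everywhere as $r\to0$. Applying \eqref{cau:weak} to
$\mu-\mu_k$ shows that $\Ct_r\mu$ is Cauchy in $\nu$-measure. It
therefore converges almost everywhere along a sequence.
\end{proof}

The last lemma of this section is a form of Davie--{\O}ksendal duality;
compare \cite[Section~4.3]{TolsaBook} and \cite[Lemma~4.1]{GJWZ}.

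\begin{lemma}\label{cau:cutoff}
Let $\nu$ be admissible, let $\nu(F)>0$, and let $f\colon F\to\ell^q$ be
bounded and Borel. For each $r>0$ there is a Borel function
$h\colon F\to[0,1]$ such that
\[
 \int_Fh\,d\nu\ge\tfrac12\nu(F),\qquad
 \sup_{w\in\CC}\Bigl\|\int_Fk_r(z-w)h(z)f(z)\,d\nu(z)\Bigr\|
 \le C\|f\|_\infty.
\]
\end{lemma}

\begin{proof}
The functions $h\colon F\to[0,1]$ satisfying the first inequality form a
weakly compact convex set $\mathcal H\subset L^2(\nu|_F)$. Let $\eta$
range over the finitely supported $\ell^{q'}$-valued measures of
variation at most one, and set
\[
 \Psi(h,\eta)=\operatorname{Re}\int_Fh\,\langle f,\Ct_r\eta\rangle\,d\nu.
\]
By Lemma~\ref{cau:vector} for $q'$, the indicator $h$ of
$F\cap\{\|\Ct_r\eta\|\le2C/\nu(F)\}$ belongs to $\mathcal H$. It
satisfies $\Psi(h,\eta)\le2C\|f\|_\infty$. By the minimax
theorem~\cite{Sion}, a single $h\in\mathcal H$ satisfies this bound for
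all $\eta$. Now take $\eta=u\delta_w$ with $\|u\|\le1$.
\end{proof}

\section{Local polynomial bounds on function spaces}\label{sec:local}

Let $X,X'$ be spaces of functions on a measure space $(\Omega,m)$.
We assume that they are, in either order, the spaces $L^p$ and $L^{p'}$,
or a sequence space with a $1$-unconditional basis and its dual.
Let $N$ be multiplication by $\lambda\in L^\infty(m)$ on $X$. We say that
$K$ is \emph{$q$-factorable} if
\begin{equation}\label{loc:factor}
 Kx=\langle Bx,a(\cdot)\rangle,\qquad Bx=\int_\Omega xb\,dm,
\end{equation}
where $a\colon\Omega\to\ell^{q'}$ and $b\colon\Omega\to\ell^q$ are
measurable, $\|a(\cdot)\|\in X$ and $\|b(\cdot)\|\in X'$.
The transpose of $K$ on $X'$ is then $q'$-factorable.

Fix such a $K$ and set $T=N+K$. Choose strictly positive $a_0\in X$ and
$b_0\in X'$. Replacing $a,b$ by $(a_0,0,a)$ and $(0,b_0,b)$ does not
change $K$, so we assume that $a$ and $b$ vanish nowhere. Define
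\[
 \tau(F)=\int_{\lambda^{-1}(F)}\|a\|\|b\|\,dm,\qquad
 \mu(F)=\int_{\lambda^{-1}(F)}b\otimes a\,dm.
\]
Then $\supp\tau=\sigma(N)$. Conditional expectation gives $\mu=M_0\tau$
with a Borel map $M_0\in L^1(\tau;\Nuc)$. For $G\in L^\infty(\tau;\ell^q)$,
set
\[
 JG=\langle G\circ\lambda,a\rangle,\qquad
 \mu(G)=\int M_0G\,d\tau,\qquad
 (\mathcal TG)(w)=wG(w)+\mu(G).
\]
Since $|JG|\le\|G\|_\infty\|a\|$, the map $J$ is bounded into $X$, and
\begin{equation}\label{loc:model}
 BJG=\mu(G),\qquad TJ=J\mathcal T.
\end{equation}
For an open disk $U$, write $\|\varphi\|_U=\sup_U|\varphi|$. Let $X_T(U)$
be the set of $x\in X$ for which there is $C_x$ with
\[
 \|\varphi(T)x\|\le C_x\|\varphi\|_U\qquad(\varphi\in\CC[z]).
\]
The two lemmas and the proposition below adapt
\cite[Lemmas~3.5 and~4.2, Proposition~4.4]{GJWZ} to this setting.
From now on, constants may depend on all the fixed data.

\begin{lemma}\label{loc:regular}
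Let $z_0\in U\cap\sigma(N)$ satisfy $|\mu|(B(z_0,t))=o(t)$ as $t\to0$.
Suppose that $\Ct_{r_n}\mu(z_0)\to\Theta_0$ in norm for some $r_n\to0$,
and that $I-\Theta_0$ is invertible. Then $X_T(U)\ne\{0\}$.
\end{lemma}

\begin{proof}
The integral $\mathcal C\mu(z)=\int(z-w)^{-1}d\mu(w)$ converges absolutely
on a Borel set $Z$ whose complement has area zero. For $r=r_n$, let
$\mu'$ be the restriction of $\mu$ to $B(z_0,2r)$, and let
$\mu''=\mu-\mu'$. For $z\in B(z_0,r)$,
\[
 \|\mathcal C\mu''(z)-\Ct_r\mu(z_0)\|
 \le\frac{\|\mu'\|}r+2r\int\frac{d|\mu''|(w)}{|w-z_0|^2}.
\]
Both terms tend to zero as $n\to\infty$; for the second, sum over dyadic
annuli. Fix $\delta>0$ and let
$Y=\{z\in Z\cap B(z_0,r):\|\mathcal C\mu'(z)\|>\delta\}$. On $Z$ we have
$\Ct_s\mu'\to\mathcal C\mu'$ as $s\to0$. Thus \eqref{cau:weak}, Fatou's
lemma and Lemma~\ref{cau:known}(1) give
$\gamma(Y)\le C\|\mu'\|/\delta=o(r)$.

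Fix $n$ so large that $B(z_0,r)\subset U$, $\gamma(Y)<c_0r$, and
$\|\mathcal C\mu-\Theta_0\|\le2\delta$ almost everywhere on
$B(z_0,r)\setminus Y$. If $\delta$ was chosen small enough, then
\[
 Q(z)=(I-\mathcal C\mu(z))^{-1}(I-\Theta_0)
\]
exists and satisfies $\|Q-I\|\le1/(2C_0)$ almost everywhere on this set.
Take $h$ from Lemma~\ref{cau:known}(4), and define
\[
 G_\varphi(w)=\int\frac{\varphi(z)(z-z_0)h(z)Q(z)}{z-w}\,dm_2(z).
\]
This function is norm-continuous, and
$\|G_\varphi\|_\infty\le C\|\varphi\|_U$. For $e\in\ell^q$, Fubini's
theorem gives
\[
 G_{z\varphi}e-\mathcal T(G_\varphi e)
 =\int\varphi(z)(z-z_0)h(z)\,(I-\mathcal C\mu(z))Q(z)e\,dm_2(z)=0,
\]
because $(I-\mathcal C\mu)Q$ is constant and $h$ represents evaluation at
$z_0$. Hence $\varphi(T)J(G_1e)=J(G_\varphi e)$, and $J(G_1e)\in X_T(U)$.

Finally, $\|G_1(z_0)-I\|=\|\int h(Q-I)\,dm_2\|\le\frac12$. Thus $G_1$ is
invertible near $z_0$. Since $z_0\in\sigma(N)$, we have
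$(G_1\circ\lambda)^*a\ne0$ on a set of positive measure. So $J(G_1e)\ne0$
for some coordinate vector $e$.
\end{proof}

Now let $\nu\ne0$ be admissible, with $\supp\nu\subset U\cap\sigma(N)$.
Take $r_n$ and $\Theta$ from Lemma~\ref{cau:operator}. Write
$\tau=\rho\nu+\tau_s$ with $\tau_s\perp\nu$, and set $M=\rho M_0$.
Let $\mathcal S$ be the set of $z\in\supp\nu$ for which
\begin{equation}\label{loc:equation}
 (I-\Theta(z))f=M(z)e
\end{equation}
has a solution $f,e\in\ell^q$ with $f\ne0$. As a projection of a Borel
set, $\mathcal S$ is $\nu$-measurable.

\begin{lemma}\label{loc:singular}
If $\nu(\mathcal S)>0$, then $X_T(U)\ne\{0\}$.
\end{lemma}

\begin{proof}
The Jankov--von Neumann theorem \cite[Theorem~18.1]{Kechris} gives
$\nu$-measurable solutions $f(z)\ne0$ and $e(z)$ of \eqref{loc:equation}
on $\mathcal S$. By separability and Egorov's theorem, there are
$u\in\ell^{q'}$ and a Borel set $F\subset\mathcal S$ with $\nu(F)>0$ and
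$\tau_s(F)=0$ on which the following hold: $f$ and $e$ are bounded and
Borel, $\operatorname{Re}\langle f,u\rangle\ge1$, and
$\Ct_{r_n}\mu\to\Theta$ uniformly. Let $h_n$ be given by
Lemma~\ref{cau:cutoff} for $r=r_n$, and set
\[
 G_{n,\varphi}(w)=\int_Fk_{r_n}(z-w)\,\varphi(z)h_n(z)f(z)\,d\nu(z)
 +(\mathbf1_F\varphi h_ne)(w).
\]

We claim that $\|G_{n,\varphi}\|_\infty\le C\|\varphi\|_U$ uniformly in
$n$. Choose an open disk $U'$ with $\supp\nu\subset U'$ and
$\overline{U'}\subset U$. For $w\notin U'$ the kernel is uniformly bounded.
For $w\in U'$, Cauchy's estimate gives
$|\varphi(z)-\varphi(w)|\le C\|\varphi\|_U|z-w|$. This reduces the claim
to $\varphi=1$, which is Lemma~\ref{cau:cutoff}.

Let $c_{n,\varphi}=\int_F\varphi h_nf\,d\nu$. By \eqref{loc:equation},
\[
 \mu(G_{n,\varphi})
 =\int_F\varphi h_n\bigl((\Ct_{r_n}\mu)f+Me\bigr)d\nu
 =c_{n,\varphi}+o(1).
\]
The growth condition gives
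$G_{n,z\varphi}(w)-wG_{n,\varphi}(w)=c_{n,\varphi}+O(r_n)$ uniformly in
$w$. Therefore $\|G_{n,z\varphi}-\mathcal TG_{n,\varphi}\|_\infty\to0$.
By induction on the degree,
\[
 \|\varphi(\mathcal T)G_{n,1}-G_{n,\varphi}\|_\infty\to0.
\]
Let $G$ be a weak-star cluster point of $(G_{n,1})$ in
$L^\infty(\tau;\ell^q)=L^1(\tau;\ell^{q'})^*$. Both $\mu(\cdot)$ and
$\mathcal T$ are weak-star continuous, so
\[
 \|\varphi(\mathcal T)G\|_\infty\le C\|\varphi\|_U,\qquad
 \operatorname{Re}\langle\mu(G),u\rangle\ge\tfrac12\nu(F).
\]
By \eqref{loc:model}, $JG\in X_T(U)$ and $BJG\ne0$.
\end{proof}

\begin{proposition}\label{loc:main}
If $U\cap\sigma(N)$ contains the support of a nonzero admissible measure
$\nu$, then $X_T(U)\ne\{0\}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{loc:singular}, we may assume $\nu(\mathcal S)=0$.
Then for $\nu$-almost every $z$ the operator $I-\Theta(z)$ is injective.
It is invertible by the Fredholm alternative, and so $z\notin\mathcal S$
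forces $M(z)=0$. Thus $|\mu|\perp\nu$. Differentiation of measures and
the growth condition give $|\mu|(B(z,t))=o(t)$ for $\nu$-almost every $z$.
Hence Lemma~\ref{loc:regular} applies at $\nu$-almost every point.
\end{proof}

\section{Moving eigenvalues by small perturbations on
\texorpdfstring{$\ell^1$}{l1}}\label{sec:move}

In this section every space $\CC^n$ carries the $\ell^1$ norm. For a
matrix $L$, a column $u$ and a row $v$, we have
\[
 \|L\|\le\|L\|_\Nuc\le\sum_i\max_j|L_{ij}|,\qquad
 \|uv\|_\Nuc\le\|u\|_1\|v\|_\infty.
\]
Also $\|L\|_\Nuc\le\operatorname{rank}(L)\,\|L\|$.
The first lemma exhibits a small nuclear perturbation of a diagonal
matrix whose resolvent has a large matrix element along a whole segment.

\begin{lemma}\label{mov:amplifier}
Let $\alpha\ne0$, let $V$ be an open set containing the segment
$[0,\alpha]$, and let $\varepsilon>0$. There are a diagonal matrix
$\Lambda_0$ with entries in $V\setminus[0,\alpha]$, a strictly lower
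triangular matrix $L$, a column $u$ and a row $v$ such that
$\|L\|_\Nuc+\|u\|_1<\varepsilon$, $\|v\|_\infty\le1$, and
\[
 A(z)=v(z-\Lambda_0-L)^{-1}u
\]
satisfies $|A|>1/\varepsilon$ on $[0,\alpha]$.
\end{lemma}

\begin{proof}
Choose $\rho>0$ such that $\alpha\mathcal I\subset V$, where
$\mathcal I=[-\rho,1+\rho]$. For $t\in[0,1]$ and $0<\delta<\rho/2$, let
\[
\begin{aligned}
 H_\delta(t)
 &=\iint_{x,y\in\mathcal I,\ x<y}
   \frac{dx\,dy}{(t-x-i\delta)(t-y+i\delta)}\\
 &=\int_{\mathcal I}
   \frac{\log(t+\rho-i\delta)-\log(t-y-i\delta)}{t-y+i\delta}\,dy.
\end{aligned}
\]
The first logarithm contributes $O(1)$, uniformly in $t$ and $\delta$.
So does the second on the range $|t-y|\ge\rho$. What remains is
\[
 -\int_{-\rho}^\rho\frac{\log(\xi-i\delta)}{\xi+i\delta}\,d\xi
 =2\pi i\log(-2i\delta)+O(1),
\]
as we see by moving the path to the lower semicircle. Thus
$|H_\delta|\to\infty$ uniformly on $[0,1]$ as $\delta\to0$.

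Fix $s>0$ with $2s|\mathcal I|<\varepsilon$. Then fix $\delta$ so small
that $\alpha(\mathcal I\pm i\delta)\subset V$ and
$s^2|\alpha|^{-2}|H_\delta|>2/\varepsilon$ on $[0,1]$. Let
$h=|\mathcal I|/n$ and $x_j=-\rho+jh$ for $1\le j\le n$.
On $\CC^n\oplus\CC^n$ set
\[
 \Lambda_0=\operatorname{diag}\bigl(\alpha(x_j+i\delta)\bigr)\oplus
           \operatorname{diag}\bigl(\alpha(x_k-i\delta)\bigr).
\]
Let $u$ have entries $sh$ on the first summand and $0$ on the second.
Let $v$ have entries $0$ on the first summand and $1$ on the second.
Let $L$ have the entry $sh$ in position $(n+k,j)$ when $1\le j<k\le n$,
and zeros elsewhere. Then $\|L\|_\Nuc+\|u\|_1\le2s|\mathcal I|$, and
\[
 A(\alpha t)=\frac{s^2}{\alpha^2}\sum_{j<k}
 \frac{h^2}{(t-x_j-i\delta)(t-x_k+i\delta)}.
\]
As $n\to\infty$ this tends to $s^2\alpha^{-2}H_\delta(t)$ uniformly on
$[0,1]$.
\end{proof}

Let $P$ denote the coordinate projection onto the first basis vector
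$e_0$.

\begin{lemma}\label{mov:nuclear}
Let $\alpha\ne0$, let $V\supset[0,\alpha]$ be open, and let
$\varepsilon>0$. There are a diagonal matrix $\Lambda$ with entries in
$V$ and first entry $\alpha$, and a matrix $S$, such that
\[
 \|S-\Lambda\|_\Nuc<\varepsilon,\qquad \sigma(S)\subset V,\qquad
 \Pi P=P\Pi=P,
\]
where $\Pi$ is the Riesz projection of $S$ at $0$.
\end{lemma}

\begin{proof}
We may assume that $V$ contains the $2\varepsilon$-neighborhood of
$[0,\alpha]$. Let $V'$ be the $\varepsilon$-neighborhood. The entries of
$\Lambda$ will lie in $V'$, so $\sigma(S)\subset V$ will follow from the
norm estimate. Apply Lemma~\ref{mov:amplifier} with $V'$ and
$\varepsilon_1=\varepsilon/(2+2|\alpha|)$.

Let $O$ be the interior of a thin ellipse with foci $0$ and $\alpha$ and
perimeter less than $3|\alpha|$. Let $\psi\colon\mathbb D\to O$ be
conformal with $\psi(0)=0$, and let $a=\psi^{-1}(\alpha)$. Choose
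$R\in(1,1/|a|)$ such that $\psi$ is univalent near $\{|w|\le R\}$, and set
$O'=\psi(R\mathbb D)$ and $\Gamma=\partial O'$. We take $O$ so thin and
$R$ so close to $1$ that $\overline{O'}$ lies in $V'$, contains no entry
of $\Lambda_0$, and has $|A|>1/\varepsilon_1$ on it.

\smallskip\noindent\textbf{Step 1.} Define
\[
 b_n(w)=w^{n+1}\frac{1-\bar aw}{w-a},\qquad
 \Phi_n=\frac{b_n}{b_n-1}\circ\psi^{-1}.
\]
On the unit circle $|b_n|=1$, and $\arg b_n$ increases by $2\pi n$ at the
rate $n+O(1)$. For large $n$, the equation $b_n=1$ therefore has $n$
simple roots $w_1,\dots,w_n$ on the circle, with gaps $2\pi/(n+O(1))$.
Fix $r\in(|a|,1)$. On $r\le|w|\le R$ we have
$\log|b_n(w)|=(n+O(1))\log|w|$, so there are no other roots in this
annulus. By Hurwitz's theorem, there is exactly one root $w_0$ in
$|w|<r$, and $w_0\to a$.

Thus, on $\overline{O'}$, the function $\Phi_n$ vanishes only at $0$ and
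has simple poles at $\zeta_j=\psi(w_j)$, $0\le j\le n$, where
$\zeta_0\to\alpha$. Since $\Phi_n\to0$ uniformly on a small circle about
$\alpha$, its residue at $\zeta_0$ tends to zero. The other residues give
a Riemann sum:
\begin{equation}\label{mov:residues}
 \sum_{j=1}^n|\operatorname{Res}_{\zeta_j}\Phi_n|
 =\sum_{j=1}^n\frac{|\psi'(w_j)|}{|b_n'(w_j)|}
 \longrightarrow\frac{\operatorname{length}(\partial O)}{2\pi}<|\alpha|.
\end{equation}
Also, $\Phi_n\to1$ uniformly on a neighborhood of $\Gamma$.

\smallskip\noindent\textbf{Step 2.}
By the Plemelj--Privalov theorem, the Cauchy projection $P_+$ is bounded
on the H\"older space $C^{1/2}(\Gamma)$. Its range $\mathcal A$ consists
of the functions that extend holomorphically to $O'$. The operators
$h\mapsto P_+(\Phi_nh)$ on $\mathcal A$ tend to the identity in norm.
So for large $n$ there are $h_n\in\mathcal A$ with $P_+(\Phi_nh_n)=1/A$,
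and $h_n\to1/A$ uniformly on $\overline{O'}$. Since $P_+$ removes the
principal parts of $\Phi_nh_n$, we obtain
\begin{equation}\label{mov:return}
 1-A(z)c(z)=A(z)h_n(z)\Phi_n(z),\qquad
 c(z)=\sum_{j=0}^n\frac{c_j}{z-\zeta_j},
\end{equation}
where $c_j=-h_n(\zeta_j)\operatorname{Res}_{\zeta_j}\Phi_n$. Here
$c_0\to0$. By \eqref{mov:residues},
$\sum_{j\ge1}|c_j|\le|\alpha|\varepsilon_1$ for large $n$.

\smallskip\noindent\textbf{Step 3.}
Choose $\kappa$ with $\kappa^2=c_0$, and set
\begin{equation}\label{mov:realization}
 Z=\operatorname{diag}(\zeta_0,\dots,\zeta_n),\quad
 f=(\kappa,c_1,\dots,c_n)^{\mathsf T},\quad g=(\kappa,1,\dots,1).
\end{equation}
Then $g(z-Z)^{-1}f=c(z)$. Define
\[
 S=\begin{pmatrix}Z&fv\\ug&\Lambda_0+L\end{pmatrix},\qquad
 \Lambda=\operatorname{diag}(\alpha,\zeta_1,\dots,\zeta_n)\oplus\Lambda_0.
\]
We have
\[
 \|S-\Lambda\|_\Nuc\le|\zeta_0-\alpha|+\|f\|_1+\|u\|_1+\|L\|_\Nuc
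 \le\varepsilon/2+o(1).
\]
The Schur complement formula gives
\[
 \det(z-S)=\det(z-Z)\det(z-\Lambda_0)\,(1-A(z)c(z)).
\]
By \eqref{mov:return}, the only eigenvalue of $S$ in $\overline{O'}$ is
$0$.

The resolvents of $Z$ and $\Lambda_0+L$ are bounded on $\Gamma$, uniformly
in $n$. Solving $(z-S)(x,y)=(x',y')$ reduces to a system for the two
scalars $gx$ and $vy$, with matrix
$\left(\begin{smallmatrix}1&-c\\-A&1\end{smallmatrix}\right)$.
On $\Gamma$ its entries are bounded and its determinant tends uniformly
to $1$. Hence $(z-S)^{-1}$ is bounded on $\Gamma$, uniformly in $n$, and
so is $\Pi$. Now
\[
 \Pi-I=\frac1{2\pi i}\int_\Gamma
       \frac{(z-S)^{-1}(S-\alpha)}{z-\alpha}\,dz.
\]
Both $(S-\alpha)P$ and $P(S-\alpha)$ have norm
$O(|\zeta_0-\alpha|+|\kappa|)$. Therefore $\|\Pi P-P\|\to0$ and
$\|P\Pi-P\|\to0$.

\smallskip\noindent\textbf{Step 4.}
The rank-one idempotent $P'=\Pi P\Pi/\operatorname{tr}(P\Pi)$ satisfies
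$\Pi P'=P'\Pi=P'$ and $\|P'-P\|\to0$. Let $W=I+(2P'-I)(P-P')$. Then
$WP=P'W$. Since $W-I$ has rank at most two, $\|W-I\|_\Nuc\to0$, and hence
$\|W^{-1}SW-S\|_\Nuc\to0$. For large $n$, the matrix $W^{-1}SW$ has all
the required properties.
\end{proof}

For the operator norm, the diagonal entries can be kept real.

\begin{lemma}\label{mov:real}
Let $0<\alpha\le1$ and $\varepsilon>0$. There are a diagonal matrix
$\Lambda$ with entries in $[0,1]$ and first entry $\alpha$, and a
nilpotent matrix $S$, such that $\|S-\Lambda\|<\varepsilon$.
\end{lemma}

\begin{proof}
We first prove the following claim. If a matrix $t$ has spectrum in
$\overline{B(\beta,r)}$ and $\eta>0$, then there are matrices $C$ and $s$
with
\[
 \|C-\beta I\|\le6r,\qquad \|s-t\oplus C\|<\eta,\qquad \sigma(s)=\{\beta\}.
\]
Assume $\beta=0$. If $t$ is a scalar $\zeta_0$, write
\[
 \frac{z^{n+1}}{(z^n-(2r)^n)(z-\zeta_0)}
 =1-\sum_{j=0}^n\frac{c_j}{z-\zeta_j}.
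\]
Then $c_0\to0$, while $|\zeta_j|=2r$ and $|c_j|\le4r/n$ for $j\ge1$.
With the notation \eqref{mov:realization}, the matrix $s=Z+fg$ has
characteristic polynomial $z^{n+1}$. Its lower right $n\times n$ block
$C$ has norm at most $6r$, and $\|s-t\oplus C\|=O(|\kappa|)\to0$.
For general $t$, perturb $t$ slightly to a diagonalizable matrix with
spectrum in the same disk. Apply the scalar case to each vector of an
eigenbasis, with a tolerance depending on that basis, and let $C$ be the
direct sum of the resulting blocks. This proves the claim.

Now let $r=\alpha/k$. Start from the scalar $\alpha$ and apply the claim
successively with $\beta=\alpha-jr$ and $\eta=r/k$, for $j=1,\dots,k$.
The last matrix is nilpotent and lies within $7r$ of
$\alpha\oplus\bigoplus_j(\alpha-jr)I$. Take $k$ large.
\end{proof}

We treat two cases together from now on.
\begin{enumerate}
\item[(N)] $\|\cdot\|_*$ is the nuclear norm, and $V$ is open and
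star-shaped about $0$.
\item[(C)] $\|\cdot\|_*$ is the operator norm, and $V=[0,1]$.
\end{enumerate}
A \emph{star} is a finite union of segments issuing from $0$.
The next proof joins nilpotent blocks into a single chain, a device also
used in \cite{Claude} and \cite[Lemma~2.4]{Badea}.

\begin{lemma}\label{mov:chain}
Let $t$ be a matrix on $\CC^d$ with a basis of eigenvectors
$x_1,\dots,x_d$ and eigenvalues in $V\setminus\{0\}$. For each
$\varepsilon>0$ there are a diagonal matrix $\Lambda'$ with entries in
$V$ and a matrix $s$ on $\CC^{d'}=\CC^d\oplus\CC^{d'-d}$ with the
following properties.
\begin{enumerate}
\item $\|s-t\oplus\Lambda'\|_*<\varepsilon$ and $\sigma(s)\subset V$.
\item Suppose that the $\CC^d$-component of $y\in\CC^{d'}$ is not in
$\spn\{x_1,\dots,x_k\}$. Then for every $j\le k$, every star $\Sigma$ and
every $\eta>0$, there is a polynomial $\varphi$ with $\varphi(s)y=x_j$
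and $|\varphi|<\eta$ on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{mov:nuclear} or Lemma~\ref{mov:real} to the eigenvalue
of each $x_j$. Identify $e_0$ with $x_j$, and use disjoint sets of new
coordinates for different $j$. Let $s_0$ be the direct sum of the
resulting matrices $S_j$. The inclusions of the summands and the
projections onto them have norms bounded in terms of $x_1,\dots,x_d$
alone. Hence (1) holds for $s_0$ if the tolerances are small.

Let $\Pi$ be the Riesz projection of $s_0$ at $0$. Its range is
$G_1\oplus\dots\oplus G_d$, where $G_j$ is the generalized kernel of
$S_j$. Let $\xi_j(y)$ be the coefficient of $x_j$ in the
$\CC^d$-component of $y$. By the two lemmas, $x_j\in G_j$ and
$\xi_j\Pi=\xi_j$. Also $\xi_j$ vanishes on $G_i$ for $i\ne j$.

Choose bases of $G_1,\dots,G_d$ in which $s_0$ is strictly upper
triangular, and list them in this order as $y_1,y_2,\dots$. Add to $s_0$
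a small multiple of the operator that sends $y_i$ to $y_{i-1}$ for $i>1$
and vanishes on $y_1$ and on $\ker\Pi$. For a suitable multiple, the
resulting matrix $s$ satisfies (1), has the same Riesz projection $\Pi$,
and has nonzero superdiagonal entries in the basis $(y_i)$. Then every
invariant subspace of $s$ in $\operatorname{ran}\Pi$ is spanned by an
initial segment of $(y_i)$.

Let $y$ be as in (2). Some $\xi_l$ with $l>k$ is nonzero at $\Pi y$, so
$\Pi y\notin G_1\oplus\dots\oplus G_k$. The cyclic subspace of $s\Pi y$
therefore contains $G_1\oplus\dots\oplus G_k$. Since $\Pi$ is a
polynomial in $s$, there is a polynomial $\varphi_0$ with
\[
 \varphi_0(0)=0,\qquad \varphi_0(s)y=x_j.
\]
A star has empty interior and connected complement. By Lavrentiev's
theorem, there is a polynomial $\chi$ with $\chi(0)=1$ and $|\chi|\le2$
on $\Sigma$ that is arbitrarily small on $\Sigma$ outside any prescribed
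neighborhood of $0$. Then $\varphi=\varphi_0\cdot(1-(1-\chi)^{d'})$ can
be made smaller than $\eta$ on $\Sigma$. Since $z^{d'}$ divides
$(1-\chi)^{d'}$ and $s^{d'}x_j=0$, we have $\varphi(s)y=x_j$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

We begin with the positive results.

\begin{proposition}\label{fin:hyper}
Let $X$ be an $L^p$ space, $1\le p<\infty$, or a sequence space with a
$1$-unconditional basis. Let $N$ be multiplication by a bounded function
$\lambda$, and let $K$ be $q$-factorable for some $1<q<\infty$.
If $T=N+K$ is not scalar, then it has a nontrivial hyperinvariant
subspace.
\end{proposition}

\begin{proof}
Eigenspaces are hyperinvariant, so assume that $T$ has no eigenvalues.
A Fredholm multiplication operator has index zero. Hence $T-z$ is
invertible whenever $N-z$ is Fredholm, and
$\sigma(T)=\sigma_{\mathrm e}(N)$. If this set is disconnected, the range
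of a Riesz projection is hyperinvariant.

Suppose that $\sigma_{\mathrm e}(N)=\{c\}$. For $\varepsilon>0$, the
restriction of $N$ to the functions supported in
$\{|\lambda-c|\ge\varepsilon\}$ has empty essential spectrum, so this
subspace is finite-dimensional. Thus $N-c$ is compact. Lomonosov's
theorem~\cite{Lomonosov} applies to the nonzero compact operator $T-c$.

In the remaining case $\sigma(N)$ contains a nondegenerate continuum, so
$\gamma(\sigma(N))>0$; see \cite[Chapter~1]{TolsaBook}.
By Lemma~\ref{cau:known}(1), $\sigma(N)$ carries a nonzero admissible
measure. This measure has no atoms, so it gives positive mass to two open
disks $U_1,U_2$ with disjoint closures. Restrict it to compact subsets of
these disks and apply Proposition~\ref{loc:main} to $T$ on $X$ and to
$T^*$ on $X^*$. We find that $X_T(U_1)\ne\{0\}$, and that some nonzero
$y\in X^*$ satisfies $\|\varphi(T^*)y\|\le C\|\varphi\|_{U_2}$.

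By Runge's theorem, there are polynomials $\varphi_n$ tending uniformly
to $1$ on $U_1$ and to $0$ on $U_2$. For $x\in X_T(U_1)$,
\[
 \langle x,y\rangle=\langle(1-\varphi_n)(T)x,y\rangle
 +\langle x,\varphi_n(T^*)y\rangle\longrightarrow0.
\]
So the closure of $X_T(U_1)$ is nonzero and proper. It is hyperinvariant,
because every operator commuting with $T$ preserves $X_T(U_1)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main:Lp} and~\ref{main:small}]
Write $Kx=\sum_js_j\langle x,\beta_j\rangle\alpha_j$ as in the
introduction. By Proposition~\ref{fin:hyper}, it suffices to find a
factorization \eqref{loc:factor}.

On $L^p$ with $1<p<\infty$, take $q=p'$, $a=(s_j^{1/p}\alpha_j)_j$ and
$b=(s_j^{1/p'}\beta_j)_j$. Then $\int\|a\|_p^p\,dm$ and
$\int\|b\|_{p'}^{p'}\,dm$ are at most $\sum s_j$.

On $L^1$, suppose that $\sum s_j^r<\infty$ with $r<1$. Choose $q>1$ with
$(1-r)q\ge r$, and take $a=(s_j^r\alpha_j)_j$ and
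$b=(s_j^{1-r}\beta_j)_j$. Then $\|a\|_{q'}\le\|a\|_1\in L^1$ and
$\|b\|_q^q\le\sum s_j^{(1-r)q}<\infty$ almost everywhere.

A space with an unconditional basis can be renormed so that the basis is
$1$-unconditional. If the sum is finite, take $q=2$,
$a=(s_j\alpha_j)_j$ and $b=(\beta_j)_j$.
\end{proof}

We turn to the counterexamples. The projections $Q_n$ below, which are
bounded because the norm is that of $\ell^1$, and their use in Step~3
follow ideas of Read~\cite{Read1,Read2}.

\begin{proof}[Proof of Theorems~\ref{main:l1} and~\ref{main:herm}]
We work in case (N) for Theorem~\ref{main:l1} and in case (C) for
Theorem~\ref{main:herm}.

\smallskip\noindent\textbf{Step 1. The finite stages.}
We construct increasing coordinate subspaces $X_n=\CC^{d_n}$ of $\ell^1$,
decreasing sets $V_n$ as in (N) or (C), numbers $\delta_n>0$, and
diagonalizable operators $t_n$ on $X_n$ such that
\[
 \sigma(t_m)\subset V_n\setminus\{0\}\qquad(m\le n).
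\]
Each coordinate $e_i$ receives a label $\lambda_i\in\CC$ when it is
introduced. Once $t_n$ is chosen, we fix a basis $(w_{n,j})_{j\le d_n}$
of eigenvectors, with eigenvalues $\alpha_{n,j}$. We scale it so that
\begin{equation}\label{fin:scale}
 \Bigl\|\sum_jc_jw_{n,j}\Bigr\|\ge2\sum_j|c_j|
\end{equation}
for all scalars $c_j$. Set $W_n=\max\{\|w_{m,j}\|:m\le n,\ j\le d_m\}$.

Start with $X_0=\CC$, $t_0=1$, $\lambda_1=1$ and
$0<\delta_0<\min\{\varepsilon,1\}/4$. Let $V_0=B(0,2)$ in case (N) and
$V_0=[0,1]$ in case (C). Stage $n\ge1$ has three parts.

(a) For every $m<n$ and $j\le d_m$, adjoin to $X_{n-1}$ a new coordinate
$e_{n,m,j}$ with label $\alpha_{m,j}$. Call the enlarged space $X_n'$,
and let $P_n$ be the coordinate projection of $\ell^1$ onto it. Extend
$t_{n-1}$ to an operator $t_n'$ on $X_n'$ by declaring
\[
 g_{n,m,j}=w_{m,j}+e_{n,m,j}
\]
to be an eigenvector with eigenvalue $\alpha_{m,j}$. Order an eigenbasis
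of $t_n'$ by listing the $g_{n,m,j}$ with $m$ increasing, followed by the
$w_{n-1,j}$. Apply Lemma~\ref{mov:chain} with $V=V_{n-1}$. It gives
$X_n\supset X_n'$ and operators $\tilde t_n=t_n'\oplus\Lambda'$ and $s_n$
on $X_n$ such that
\begin{equation}\label{fin:first}
 W_{n-1}\|s_n-\tilde t_n\|_*\le\delta_{n-1}.
\end{equation}
Label the additional coordinates by the entries of $\Lambda'$.

(b) Let $\Sigma_n\subset V_{n-1}$ be the star joining $0$ to the
eigenvalues of $s_n$ and of $t_0,\dots,t_{n-1}$. Set
$\eta_n=2^{-n}/W_{n-1}$. For $m<n$, define
\[
\begin{gathered}
 B_{n,m}=\spn\{g_{n,l,j}:l\le m,\ j\le d_l\},\\
 Y_{n,m}=\{y\in X_n:\|y\|\le W_{n-1},\ \dist(P_ny,B_{n,m})\ge\eta_n\}.
\end{gathered}
\]
The sets $Y_{n,m}$ are compact. By Lemma~\ref{mov:chain}(2), there is a
finite set $\mathcal P_n$ of polynomials, each of modulus less than
$\eta_n$ on $\Sigma_n$, such that
\begin{equation}\label{fin:reach}
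 \min_{\varphi\in\mathcal P_n}\|\varphi(s_n)y-g_{n,m,j}\|<2^{-n}
 \qquad(m<n,\ j\le d_m,\ y\in Y_{n,m}).
\end{equation}

(c) In case (N), let $V_n=\{z:\dist(z,\Sigma_n)<\rho\}$, where $\rho>0$
is so small that $V_n\subset V_{n-1}$ and $|\varphi|<\eta_n$ on $V_n$ for
all $\varphi\in\mathcal P_n$. In case (C), let $V_n=\Sigma_n=[0,1]$.
Choose $0<\delta_n\le\delta_{n-1}/2$ such that
\begin{equation}\label{fin:stable}
 \|\varphi(R)-\varphi(R')\|\le2^{-n}\qquad(\varphi\in\mathcal P_n)
\end{equation}
whenever $\|R\|,\|R'\|\le3$ and $\|R-R'\|\le4\delta_n$. Finally, perturb
the diagonal in a triangular form of $s_n$ to obtain $t_n$ with distinct
eigenvalues in $V_n\setminus\{0\}$ and
\begin{equation}\label{fin:second}
 W_{n-1}\|t_n-s_n\|_*\le\delta_n.
\end{equation}
This completes the induction. Note that $\lambda_i\in V_n$ for all
$i>d_n$.

\smallskip\noindent\textbf{Step 2. The operator.}
Let $D=\operatorname{diag}(\lambda_i)$, so that $\|D\|\le2$.
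Define a projection $Q_n$ of $\ell^1$ onto $X_n$ as follows. It is the
identity on $X_n$, it satisfies
\[
 Q_ne_{k,m,j}=-w_{m,j}\qquad(k>n>m),
\]
and it vanishes on all other coordinates. Then $\|Q_n\|\le W_{n-1}$ for
$n\ge1$. For an operator $u$ on $X_n$, set
\[
 \mathcal E_n(u)=uQ_n+(I-Q_n)D.
\]
This operator equals $u$ on $X_n$. For $k>n>m$,
\begin{equation}\label{fin:column}
 \mathcal E_n(u)e_{k,m,j}
 =\alpha_{m,j}e_{k,m,j}-(u-\alpha_{m,j})w_{m,j},
\end{equation}
and it equals $D$ on the remaining coordinates. Since $DX_n\subset X_n$,
we have $(I-Q_n)DQ_n=0$, and therefore
\begin{equation}\label{fin:calculus}
 \varphi(\mathcal E_n(u))=\varphi(u)Q_n+(I-Q_n)\varphi(D)
 \qquad(\varphi\in\CC[z]).
\end{equation}

Let $S_n=\mathcal E_n(s_n)$ and $T_n=\mathcal E_n(t_n)$; thus $T_0=D$.
We claim that $\mathcal E_n(\tilde t_n)=T_{n-1}$. Both operators equal
$t_{n-1}$ on $X_{n-1}$. On $e_{k,m,j}$ with $k\ge n>m$, both are given by
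the right side of \eqref{fin:column} with $u=t_{n-1}$. For $k=n$ this uses
the definition of $t_n'$, and for $m=n-1$ it uses
$t_{n-1}w_{m,j}=\alpha_{m,j}w_{m,j}$. On all other coordinates both equal
$D$. This proves the claim, and hence
\[
 S_n-T_{n-1}=(s_n-\tilde t_n)Q_n,\qquad T_n-S_n=(t_n-s_n)Q_n.
\]
These differences have finite rank. By \eqref{fin:first} and
\eqref{fin:second}, their $\|\cdot\|_*$-norms are at most $\delta_{n-1}$
and $\delta_n$. So $T_n$ converges to an operator $T=D+K$ with
\[
 \|K\|_*\le4\delta_0<\varepsilon,\qquad
 \|T-S_n\|\le4\delta_n,\qquad \|T\|,\|S_n\|\le3.
\]
In case (N), $K$ is nuclear. In case (C), $K$ is compact and all
$\lambda_i\in[0,1]$.

Let $\varphi\in\mathcal P_n$. The operator $(I-Q_n)\varphi(D)$ vanishes
on $X_n$, and $|\varphi(\lambda_i)|<\eta_n$ for $i>d_n$. Its norm is
therefore at most $(1+W_{n-1})\eta_n\le2\cdot2^{-n}$.
By \eqref{fin:stable} and \eqref{fin:calculus},
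\begin{equation}\label{fin:tail}
 \|\varphi(T)-\varphi(s_n)Q_n\|\le3\cdot2^{-n}
 \qquad(\varphi\in\mathcal P_n).
\end{equation}

\smallskip\noindent\textbf{Step 3. Every unit vector is detected.}
Fix a unit vector $x\in\ell^1$ and $m\ge0$. We show that
$Q_nx\in Y_{n,m}$ for infinitely many $n$. Otherwise
\begin{equation}\label{fin:contrary}
 \dist(P_nQ_nx,B_{n,m})<\eta_n\qquad\text{for all large }n.
\end{equation}
Let $x_{k,l,j}$ be the coordinate of $x$ at $e_{k,l,j}$. Then
\[
 P_nQ_nx=P_nx-\sum_{k>n}\sum_{l<n}\sum_jx_{k,l,j}w_{l,j}.
\]
The triple sum lies in $X_{n-1}$, so $P_nQ_nx$ has the coordinate
$x_{n,l,j}$ at $e_{n,l,j}$. For $l>m$ this coordinate vanishes on
$B_{n,m}$. Thus \eqref{fin:contrary} gives
\[
 \sum_{m<l<n}\sum_j|x_{n,l,j}|<\eta_n\qquad\text{for all large }n.
\]
Splitting the triple sum at $l=m$, we obtain
\[
 \|P_nQ_nx-P_nx\|\le W_m\|x-P_nx\|+W_{n-1}\sum_{k>n}\eta_k
 \longrightarrow0.
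\]
Hence $P_nQ_nx\to x$. By \eqref{fin:contrary}, there are vectors
$v_n\in B_{n,m}$ with $v_n\to x$. Write
$v_n=\sum_{l\le m}\sum_jc_{l,j}g_{n,l,j}$. The number $c_{l,j}$ is the
coordinate of $v_n$ at $e_{n,l,j}$. Consequently
\[
 \|v_n\|\le(1+W_m)\sum_{l,j}|c_{l,j}|
 \le(1+W_m)\|(I-P_{n-1})v_n\|\longrightarrow0.
\]
This gives $x=0$, a contradiction.

\smallskip\noindent\textbf{Step 4. Transitivity.}
Let $\mathcal M$ be a closed invariant subspace of $T$ containing a unit
vector $x$, and fix $m$. By Step~3, \eqref{fin:reach} and
\eqref{fin:tail}, there are infinitely many $n$ such that
\[
 \dist(g_{n,m,j},\mathcal M)\le4\cdot2^{-n}\qquad(j\le d_m).
\]
Since $\|g_{n,m,j}-w_{m,j}\|=1$, it follows that
$\dist(w_{m,j},\mathcal M)\le1$. By \eqref{fin:scale},
\[
 \dist(v,\mathcal M)\le\tfrac12\|v\|\qquad(v\in X_m).
\]
The union of the spaces $X_m$ is dense, so the quotient map
$\ell^1\to\ell^1/\mathcal M$ has norm at most $\frac12$. By Riesz's
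lemma, $\mathcal M=\ell^1$. Thus $T$ is transitive.
\end{proof}

\end{document}
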